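\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\NH}{\mathrm{NH}}
\newcommand{\Hom}{\mathop{\mathrm{Hom}}\nolimits}
\newcommand{\Ind}{\mathop{\mathrm{Ind}}\nolimits}
\newcommand{\Sing}{\mathop{\mathrm{Sing}}\nolimits}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
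\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Homotopy invariance and excision for homology of linear groups below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Quillen--Suslin theorem for the higher homology of linear groups. If $F$ is an infinite field, then $H_k(\SL_n(F[x_1,\ldots,x_m]);\Z)\cong H_k(\SL_n(F);\Z)$ for $k\le n-2$, whatever the number~$m$ of variables. The case $k=1$ is due to Suslin, and the case $k=2$, $n\ge5$ to Tulenbaev. More generally, $H_k(\SL_n(R);\Z)$ and $H_k(\GL_n(R);\Z)$ are homotopy invariant for smooth $F$-algebras~$R$ of arbitrary dimension, in the same range. The proof has two parts. The first carries Gaifullin's transvection unipotence argument from Torelli groups to congruence subgroups over integral domains, with a complex of congruent flags in the role of the complex of homologous curves. It yields a local-global principle and a Mayer--Vietoris theorem that do not involve the dimension of the ring. The second is a homological version of Horrocks' theorem. As applications, we obtain homotopy invariance of unstable $K$-groups over smooth local rings and weak homotopy invariance for smooth affine algebras in degrees at most $n-2$.
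\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homology over polynomial rings}
Let $F$ be a field. Quillen~\cite{Qui73} proved that $F[x_1,\ldots,x_m]$ has the same algebraic $K$-theory as~$F$. In particular, the stable linear groups over these two rings have the same homology. Statements of this kind become much more delicate when the size~$n$ of the matrices is not allowed to grow with~$m$. For~$K_0$ this is Serre's problem on projective modules, solved by Quillen~\cite{Qui76} and Suslin~\cite{Sus76}. In higher degrees one arrives at the problem of \textit{unstable homotopy invariance}: does the inclusion $\SL_n(F)\subseteq\SL_n(F[x_1,\ldots,x_m])$ induce an isomorphism on~$H_k$ for all~$m$, once $n$ is large in terms of~$k$ alone? For background on homotopy invariance of group homology, see~\cite{Knu01}, \cite{Wen12}. Our first result gives a positive answer for every infinite field.

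\begin{thm}\label{thm_poly}
Let $F$ be an infinite field and let $k\le n-2$. Then, for every~$m$, the map
$$
H_k(\SL_n(F);\Z)\longrightarrow H_k\bigl(\SL_n(F[x_1,\ldots,x_m]);\Z\bigr)
$$
is an isomorphism. The same is true for~$\GL_n$.
\end{thm}

Earlier results restrict either the degree or the number of variables. For $k=1$ the statement follows from Suslin's theorem~\cite{Sus77} that $\SL_n(F[x_1,\ldots,x_m])$ is generated by elementary matrices when $n\ge3$. For $k=2$ and $n\ge5$ it follows from Tulenbaev's theorem~\cite{Tul83} on the Steinberg group of a polynomial ring. For $m=1$ it was proved in all degrees by Knudson~\cite{Knu97}. For general $k$ and~$m$ one can combine Quillen's theorem with the stability theorems of van der Kallen~\cite{vdK80} and Nesterenko and Suslin~\cite{NeSu89}. The resulting bounds on~$n$ involve the stable rank of the ring, and so they grow with~$m$. To our knowledge, no bound independent of~$m$ was known for any $k\ge3$. For $k=2$, Theorem~\ref{thm_poly} also includes the case $n=4$, which Tulenbaev's theorem does not cover.

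Some restriction on the degree is necessary. Already for two variables, the conclusion of Theorem~\ref{thm_poly} for~$\SL_n$ fails when $(k,n)=(1,2)$, by Krsti\'c and McCool~\cite{KrMc97}, and when $(k,n)=(2,3)$, by Wendt~\cite{Wen12}.

\begin{remark}
We do not prove that the range $k\le n-2$ is sharp for $n\ge4$. We also make no claim about finite fields, since several of our arguments use general position.
\end{remark}

\subsection{Smooth algebras}
An $F$-algebra is called \textit{essentially smooth} if it is a localization of a smooth $F$-algebra. The passage from polynomial rings to such algebras was made by Lindel~\cite{Lin81} for projective modules and by Vorst~\cite{Vor81} for~$K_1$. In higher degrees we have the following.

\begin{thm}\label{thm_smooth}
Let $R$ be an essentially smooth algebra over an infinite field, let $G=\SL_n$ or $G=\GL_n$, and let $k\le n-2$. Then, for every~$m$, the map
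$$
H_k(G(R);\Z)\longrightarrow H_k\bigl(G(R[t_1,\ldots,t_m]);\Z\bigr)
$$
is an isomorphism.
\end{thm}

For $n\ge3$ the elementary group $E_n(R)$ is perfect. We put $\CK_n(R)=BE_n(R)^+$. This space is simply connected, and its homotopy groups in degrees $k\ge2$ are the \textit{unstable $K$-groups} of~$R$.

\begin{cor}\label{cor_K}
If $R$ is a local essentially smooth algebra over an infinite field, then $\pi_k\CK_n(R)\cong\pi_k\CK_n(R[t_1,\ldots,t_m])$ for $2\le k\le n-2$ and all~$m$.
\end{cor}

Let $\Sing G(R)$ be the simplicial group $[p]\mapsto G\bigl(R[t_0,\ldots,t_p]/(\sum t_i-1)\bigr)$. For smooth~$R$, its homotopy groups are those given by $\A^1$-homotopy theory, see~\cite{AHW18}. The assertion that $BG(R)\to B\Sing G(R)$ is a homology isomorphism is known as \textit{weak homotopy invariance}, see~\cite{HuWe15}.

\begin{cor}\label{cor_weak}
For $R$ and $G$ as in Theorem~\ref{thm_smooth}, the map $H_k(G(R);\Z)\to H_k(B\Sing G(R);\Z)$ is bijective for $k\le n-2$ and surjective for $k=n-1$.
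\end{cor}

\subsection{Excision}
Stable $K$-theory has Mayer--Vietoris sequences for Zariski and Nisnevich squares. On the way to Theorem~\ref{thm_smooth} we prove an unstable version, in a range that does not depend on the dimension of the rings.

\begin{thm}\label{thm_MV}
Let $n\ge3$, let $B\subseteq A$ be domains containing an infinite field, and let $S\subseteq B\setminus\{0\}$ be a multiplicative set such that $B/sB\to A/sA$ is bijective for all $s\in S$. Assume that $\SL_n(B)=E_n(B)$ and $\SL_n(A)=E_n(A)$. Then the map from $\CK_n(B)$ to the homotopy pullback of
$$
\CK_n(A)\longrightarrow\CK_n(A_S)\longleftarrow\CK_n(B_S)
$$
is $(n-2)$-connected. In particular, for $k\le n-2$, every element of $\pi_k\CK_n(A)$ that vanishes in $\pi_k\CK_n(A_S)$ comes from $\pi_k\CK_n(B)$.
\end{thm}

\subsection{Outline of the proofs of Theorems~\ref{thm_poly} and~\ref{thm_smooth}}\label{subsection_outline}
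The central idea is borrowed from Gaifullin's proof~\cite{Gai26} that the homology of the Torelli group is finitely generated in a stable range. He lets the Torelli group act on the complex of curves in a fixed homology class. The corresponding transvection lifts to a Dehn twist that centralizes the stabilizer of a simplex. Hence it acts trivially on the equivariant spectral sequence and unipotently on homology. He then shows that a unipotent module is controlled by its coinvariants. We apply both steps to a different family of kernels.

Let $A$ be a domain and let $S\subseteq A\setminus\{0\}$ be a multiplicative set. For $s\in S$ put
$$
\Gamma(s)=\Gamma_A(s)=\ker\bigl(\SL_n(A)\to\SL_n(A/sA)\bigr).
$$
If $r\in S$ clears the denominators of both $g\in\SL_n(A_S)$ and~$g^{-1}$, then $g\Gamma(r^2s)g^{-1}\subseteq\Gamma(s)$. So the groups~$\Gamma(s)$ form a base of neighbourhoods of the identity for a group topology on~$\SL_n(A_S)$, which need not be Hausdorff. For an abelian group~$C$ with trivial action, $\SL_n(A_S)$ therefore acts by conjugation on
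$$
V^k(C)=\varinjlim_{s\in S}H^k(\Gamma(s);C).
$$
Let $e_{ij}(a)$ denote the elementary transvection with entry~$a$ in position~$(i,j)$. All our results rest on the following theorem.

\begin{thm}\label{thm_unip}
Assume that $A$ contains an infinite field, $n\ge3$, and $k\le n-2$. Put $M=\binom{k+2}{2}$. Then, for all $a_1,\ldots,a_M\in A_S$,
$$
\bigl(e_{1n}(a_1)-1\bigr)\cdots\bigl(e_{1n}(a_M)-1\bigr)V^k(C)=0.
$$
\end{thm}

To prove it, we let $\Gamma(s^c)$ act on the complex of flags congruent to the standard flag modulo~$s^c$. These complexes become $(n-3)$-acyclic in the limit over~$c$. Modulo~$\Gamma(s^c)$, the transvection $e_{1n}(a)$ can be moved into an abelian normal subgroup of the stabilizer of any simplex, and this gives unipotence.

In~\cite{Gai26} the next step uses bounded generation, which is not available for our rings. Instead we use the fact that every vector of~$V^k(C)$ has an open stabilizer. Together with Theorem~\ref{thm_unip}, this forces $E_n(A_S)$ to act trivially. Triviality statements of a similar nature were proved by Calegari and Emerton~\cite{CaEm16} for the stable completed homology of~$\SL_n(\Z)$, and by Lavrenov, Sinchuk, and Voronetsky~\cite{LSV24}, using pro-groups, for~$K_2$. Since the action is trivial, passing to coinvariants loses no information. In this way we obtain Theorem~\ref{thm_MV} and a local-global principle for homology classes over~$R[t]$.

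The rest of the argument follows the classical plan of Quillen, Suslin, and Lindel. A homology class over $F[x_1,\ldots,x_m]$ that vanishes at the origin dies after stabilization. We show that, after a change of variables, one stabilization can be undone locally in the first $m-1$ variables. The local-global principle then gives Theorem~\ref{thm_poly}, and Gabber's presentation lemma together with Theorem~\ref{thm_MV} gives Theorem~\ref{thm_smooth}.

\subsection{Structure of the paper}
Section~\ref{section_ss} recalls the spectral sequences that we need, and Section~\ref{section_unip} proves Theorem~\ref{thm_unip}. In Section~\ref{section_smooth} we pass from unipotence to triviality and compare the homology of~$E_n(A_S)$ with that of its open subgroups. This comparison is applied to the local-global principle in Section~\ref{section_lg} and to Theorem~\ref{thm_MV} in Section~\ref{section_MV}. Section~\ref{section_frames} contains the local step and is independent of Sections~\ref{section_unip}--\ref{section_MV}. Theorems~\ref{thm_poly} and~\ref{thm_smooth} and their corollaries are proved in Section~\ref{section_proofs}.

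\subsection{Conventions and notation}
Rings are commutative, $F$ is an infinite field, and $n\ge3$; for $n\le2$ Theorems~\ref{thm_poly} and~\ref{thm_smooth} are trivial. Homology has integer coefficients unless others are indicated. We write $P^\vee=\Hom(P,\Q/\Z)$, and $I_Z$ denotes the augmentation ideal of a group ring~$\Z[Z]$. Chain complexes are concentrated in nonnegative degrees, and $H_*(G;X)$ is the hyperhomology of~$G$ with coefficients in a complex~$X$. A map is \textit{$r$-connected} if it is bijective on~$\pi_j$ for $j<r$ and surjective on~$\pi_r$. We use a functorial model of the plus construction.

\section{Spectral sequences}\label{section_ss}

Let a group~$G$ act on a simplicial complex~$T$ so that the stabilizer~$G_\sigma$ of each simplex fixes it pointwise. There are two spectral sequences converging to the equivariant cohomology $H^*_G(T;C)$, see~\cite[Ch.~VII]{Bro82}:
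\begin{align}
E_1^{p,q}&=\prod_{\sigma}H^q(G_\sigma;C),\label{eq_ss1}\\
E_2^{p,q}&=H^p\bigl(G;H^q(T;C)\bigr).\label{eq_ss2}
\end{align}
In~\eqref{eq_ss1}, $\sigma$ runs over representatives of the orbits of $p$-simplices. Both sequences are natural in the pair~$(G,T)$. So, if the action extends to an action of the same kind of a group $\CG\trianglerighteq G$, then $\CG/G$ acts on them. If a coset in $\CG/G$ contains an element~$h$ that fixes~$\sigma$, then this coset preserves the factor $H^q(G_\sigma;C)$ and acts on it through conjugation by~$h$, cf.~\cite[Sect.~2]{Gai26}.

Suppose that a group~$Z$ acts on a first quadrant spectral sequence and that, on some page, $I_Z^{m_q}$ annihilates the term $E^{k-q,q}$ for $0\le q\le k$. Then $I_Z^{m_0+\cdots+m_k}$ annihilates the abutment in degree~$k$, as one sees from its filtration. Here is a first use of this observation.

\begin{lem}\label{lem_abelian}
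Let $G\trianglelefteq\CG$, and let $Z\le\CG$ be an abelian subgroup normalized by~$G$. Then $I_Z^{q+1}H^q(G;C)=0$.
\end{lem}

\begin{proof}
The subgroup $Z\cap G$ is normal in~$G$ and contains $[Z,G]$. Hence conjugation by~$Z$ is trivial both on $Z\cap G$ and on $G/(Z\cap G)$. So $Z$ acts trivially on the $E_2$ page of the Lyndon--Hochschild--Serre spectral sequence of this extension.
\end{proof}

\section{Proof of Theorem~\ref{thm_unip}}\label{section_unip}

If $S$ consists of units, then $V^k(C)=H^k(\SL_n(A);C)$ and the action is trivial. Otherwise the non-units are cofinal in~$S$. Fix a non-unit $s\in S$, let $L$ be the fraction field of~$A$, and put
$$
\CO=\{a/b\mid a\in A,\ b\in 1+sA\}\subseteq L.
$$
Then $s$ lies in the Jacobson radical of~$\CO$, and $\CO/s^c\CO=A/s^cA$ for all $c\ge1$. Let $\Delta(c)$ be the kernel of $\SL_n(\CO)\to\SL_n(\CO/s^c\CO)$, so that $\Delta(c)\cap\SL_n(A)=\Gamma(s^c)$.

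Let $T$ be the Tits building of~$L^n$. Its simplices are the flags of nonzero proper subspaces, and $\dim T=n-2$. Let $\fc$ and~$\fc^-$ be the chambers fixed by the upper and the lower triangular matrices, respectively, and let $\Sigma$ be the apartment containing them. The \textit{complex of congruent flags} $T(c)\subseteq T$ is the union of the closed chambers $g\fc$ with $g\in\Delta(c)$.

\begin{lem}\label{lem_acyclic}
Put $c'=(2n-1)c$. There is an $(n-3)$-connected complex~$Y$ such that $T(c')\subseteq Y\subseteq T(c)$.
\end{lem}

\begin{proof}
We first find a whole apartment inside~$T(c)$. Let $F\subseteq A$ be an infinite field. Choose an invertible upper triangular matrix~$a$ over~$F$ such that, for each~$j$, all $j\times j$ minors in its first $j$ rows are nonzero. This is possible because each such minor is a nonzero polynomial in the entries of~$a$. For a permutation matrix~$w$, the leading principal minors of~$aw$ are nonzero. Hence $aw\fc=u_w\fc$ for a lower unitriangular matrix~$u_w$ over~$F$. Put
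$$
\lambda=\mathrm{diag}\bigl(1,s^c,\ldots,s^{(n-1)c}\bigr),\qquad h=\lambda a,\qquad \fd=h\fc^-.
$$
Then $\lambda u_w\lambda^{-1}\in\Delta(c)$ and $hw\fc=(\lambda u_w\lambda^{-1})\fc$. Thus $h\Sigma\subseteq T(c)$. Note also that $h\fc=\fc$.

Let $Y$ be the union of all apartments that lie in~$T(c)$ and contain~$\fd$. We claim that $g\fc\subseteq Y$ for every $g\in\Delta(c')$. Conjugation by~$h^{\pm1}$ sends matrices with entries in $s^r\CO$ to matrices with entries in $s^{r-(n-1)c}\CO$. So $h^{-1}gh\in\Delta(nc)$. Elements of $1+s\CO$ are units, so Gaussian elimination gives $h^{-1}gh=vb$, where $b$ is upper triangular and $v\in\Delta(nc)$ is lower unitriangular. The matrix $v'=hvh^{-1}$ lies in~$\Delta(c)$, fixes~$\fd$, and satisfies $v'\fc=g\fc$. Therefore the apartment $v'h\Sigma$ lies in~$T(c)$ and contains both $\fd$ and~$g\fc$. This proves the claim.

The connectivity of~$Y$ follows from the proof of the Solomon--Tits theorem~\cite[Theorem~4.73]{AbBr08}. Build $Y$ by adjoining its chambers in the order of their gallery distance from~$\fd$. If $\tau$ is a face of a chamber $\fe\subseteq Y$, then the unique chamber containing~$\tau$ that is closest to~$\fd$ lies in every apartment containing $\fd$ and~$\fe$, and hence in~$Y$. So each $\fe\ne\fd$ is attached along the same subcomplex as in the whole building, namely along a nonempty union of its codimension one faces. Each step is therefore a homotopy equivalence or the attachment of an $(n-2)$-cell.
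\end{proof}

Put $U=\{e_{1n}(a)\mid a\in A\}$. This group normalizes $\Gamma(s^c)$ and~$\Delta(c)$ and fixes~$\fc$. Hence $U\Gamma(s^c)$ acts on~$T(c)$. The action preserves the dimensions of subspaces, so Section~\ref{section_ss} applies.

\begin{propos}\label{propos_E1}
In the spectral sequence~\eqref{eq_ss1} for the action of\/ $\Gamma(s^c)$ on~$T(c)$, we have $I_U^{q+1}E_1^{p,q}=0$.
\end{propos}

\begin{proof}
Let $\sigma$ be a face of~$g\fc$, where $g\in\Delta(c)$. Let $W\subseteq W'$ be the smallest and the largest subspaces of the flag~$\sigma$. The matrices $1+\varphi\in\SL_n(A)$ with $\varphi(L^n)\subseteq W$ and $\varphi(W')=0$ form an abelian group~$Z$, which is a normal subgroup of the stabilizer of~$\sigma$ in~$\SL_n(A)$.

Write $e_{1n}(a)=1+a\nu$. The image of $g\nu g^{-1}$ is the line of the flag~$g\fc$, and its kernel is the hyperplane of this flag. The entries of $g\nu g^{-1}$ have a common denominator $d\in1+sA$. Since $d$ is invertible modulo~$s^c$, we may replace it by a multiple and assume that $d\in1+s^cA$. Then
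$$
u_\sigma(a)=1+ad\,g\nu g^{-1}
$$
lies in~$Z$ and is congruent to $e_{1n}(a)$ modulo~$s^c$. So $e_{1n}(a)$ preserves the factor $H^q(\Gamma(s^c)_\sigma;C)$ and acts on it through conjugation by $u_\sigma(a)\in Z$. It remains to apply Lemma~\ref{lem_abelian}.
\end{proof}

We can now finish the proof. Since $M=1+2+\cdots+(k+1)$, Proposition~\ref{propos_E1} shows that $I_U^M$ annihilates $H^k_{\Gamma(s^c)}(T(c);C)$. By Lemma~\ref{lem_acyclic}, the restriction $\widetilde H^q(T(c);C)\to\widetilde H^q(T(c');C)$ is zero for $q\le n-3$. Take the direct limit over~$c$ of the spectral sequences~\eqref{eq_ss2}. In the limit, the rows $1\le q\le n-3$ vanish and the row $q=0$ is $\varinjlim H^*(\Gamma(s^c);C)$. Hence the $U$-equivariant edge map
$$
\varinjlim_c H^k(\Gamma(s^c);C)\longrightarrow\varinjlim_c H^k_{\Gamma(s^c)}(T(c);C)
$$
is injective for $k\le n-2$, and $I_U^M$ annihilates its source. Every element of~$V^k(C)$ comes from this source for some~$s$, so $I_U^MV^k(C)=0$. Finally, any finitely many transvections $e_{1n}(a_i)$ with $a_i\in A_S$ are simultaneously conjugated into~$U$ by a matrix $\mathrm{diag}(r,1,\ldots,1,r^{-1})$ with $r\in S$. Theorem~\ref{thm_unip} follows.

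\section{Smooth unipotent modules}\label{section_smooth}

In this section $A$ and~$S$ are as in Theorem~\ref{thm_unip}, and $G=E_n(A_S)$ has the topology induced from~$\SL_n(A_S)$. A $G$-module is \textit{smooth} if each of its elements has an open stabilizer. For example, $V^k(C)$ is smooth.

We will repeatedly use the following fact. If a perfect group acts trivially on a submodule $V'\subseteq V$ and on~$V/V'$, then it acts trivially on~$V$. Indeed, $g\mapsto g-1$ is a homomorphism to the abelian group $\Hom(V/V',V')$.

\begin{propos}\label{propos_trivial}
Let $U_S=\{e_{1n}(a)\mid a\in A_S\}$. If a smooth $G$-module~$V$ satisfies $I_{U_S}^MV=0$ for some~$M$, then $G$ acts trivially on~$V$.
\end{propos}

\begin{proof}
First we show that a vector~$v$ fixed by~$U_S$ is fixed by~$G$. Choose $s\in S$ such that all $e_{ij}(s)$ fix~$v$. Suppose that $e_{ij}(a)$ fixes~$v$ for all $a\in A_S$, and let $l\ne i,j$. Since $s$ is invertible in~$A_S$, the relations
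$$
[e_{ij}(a),e_{jl}(s)]=e_{il}(as),\qquad [e_{li}(s),e_{ij}(a)]=e_{lj}(sa)
$$
show that the pairs $(i,l)$ and $(l,j)$ have the same property. As $n\ge3$, every pair of distinct indices is reached from~$(1,n)$ by such moves.

Now argue by induction on~$M$, the case $M=0$ being clear. The group $I_{U_S}^{M-1}V$ is fixed by~$U_S$, so it lies in~$V^G$. By the induction hypothesis $G$ acts trivially on~$V/V^G$, and hence on~$V$.
\end{proof}

\begin{cor}\label{cor_trivial}
The group $E_n(A_S)$ acts trivially on~$V^k(C)$ for $k\le n-2$.
\end{cor}

For the rest of the section, assume that $G$ contains $\Gamma=\SL_n(A)$. For a chain complex~$X$ of $G$-modules, put
$$
W^j(X)=\varinjlim_{\Lambda}H_j(\Lambda;X)^\vee,
$$
where $\Lambda$ runs over the open subgroups of~$G$, or equivalently over the groups~$\Gamma(s)$. This is a smooth $G$-module.

\begin{lem}\label{lem_complex}
If $G$ acts trivially on $H_*(X)$, then it acts trivially on $W^j(X)$ for $j\le n-2$.
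\end{lem}

\begin{proof}
The direct limit of the hypercohomology spectral sequences is a spectral sequence of $G$-modules $V^p\bigl(H_q(X)^\vee\bigr)\Rightarrow W^{p+q}(X)$. Apply Corollary~\ref{cor_trivial} and the perfectness of~$G$.
\end{proof}

The next proposition is our counterpart of the passage from coinvariants to the whole module in~\cite{Gai26}.

\begin{propos}\label{propos_coinv}
Assume that $G$ acts trivially on $W^j(X)$ for $j\le k$ and that $H_j(G;X)=0$ for $j<k$. Then $H_j(\Lambda;X)\to H_j(G;X)$ is an isomorphism for all $j\le k$ and all open subgroups $\Lambda\le\Gamma$.
\end{propos}

\begin{proof}
Write $h^j(\Lambda)=H_j(\Lambda;X)^\vee$. By induction on~$k$, we may assume that $h^j(\Lambda)=0$ for $j<k$ and all open $\Lambda\le\Gamma$. If $\Gamma(s)\le\Lambda\le\Gamma$, then $\Gamma(s)$ is normal in~$\Lambda$, and the Lyndon--Hochschild--Serre spectral sequence gives $h^k(\Lambda)\cong h^k(\Gamma(s))^\Lambda$. In particular, the maps in the direct system $\{h^k(\Gamma(s))\}$ are injective. Passing to the limit, we get
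\begin{equation}\label{eq_open}
h^k(\Lambda)\cong W^k(X)^\Lambda=W^k(X).
\end{equation}

Consider the standard resolution of~$\Z$ by the permutation modules $\Z\bigl[(G/\Gamma)^{p+1}\bigr]$. It gives a spectral sequence converging to~$h^*(G)$ in which $E_1^{p,q}$ is the product of the groups~$h^q$ of the stabilizers of representatives of the orbits of $(p+1)$-tuples. These stabilizers are conjugate to open subgroups of~$\Gamma$, so $E_1^{p,q}=0$ for $q<k$. Hence $h^k(G)$ is the kernel of
$$
d_1\colon h^k(\Gamma)\longrightarrow\prod_{\Gamma g\Gamma}h^k\bigl(\Gamma\cap g\Gamma g^{-1}\bigr).
$$
Under the identifications~\eqref{eq_open}, the components of~$d_1$ are $v\mapsto gv-v$, which are zero. So $h^k(G)\cong h^k(\Gamma)\cong h^k(\Lambda)$, and the proposition follows by duality.
\end{proof}

\section{Localization and the local-global principle}\label{section_lg}

For $\xi\in H_k(\SL_n(R[t]))$ and an element~$b$ of an $R$-algebra~$R'$, let $\xi(b)\in H_k(\SL_n(R'))$ be the image of~$\xi$ under the substitution $t\mapsto b$. Put
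$$
\NH_k(R)=\bigl\{\xi\in H_k(\SL_n(R[t]))\mid\xi(0)=0\bigr\}.
$$
Then $H_k(\SL_n(R[t]))=H_k(\SL_n(R))\oplus\NH_k(R)$. Let $\CN_R$ be the kernel of the evaluation $\SL_n(R[t])\to\SL_n(R)$ at $t=0$. Let $X_R$ be the reduced bar complex of~$\CN_R$, on which $\GL_n(R)$ acts by conjugation. For a subgroup $\Lambda\le\GL_n(R)$, the space $B(\CN_R\rtimes\Lambda)$ is the Borel construction for the action of~$\Lambda$ on~$B\CN_R$. This gives a natural decomposition
\begin{equation}\label{eq_split}
H_j(\CN_R\rtimes\Lambda)=H_j(\Lambda)\oplus H_j(\Lambda;X_R).
\end{equation}
In particular, $\NH_j(R)=H_j(\SL_n(R);X_R)$.

The following is an unstable analogue of Vorst's localization theorem~\cite{Vor79} for $NK$-groups.

\begin{propos}\label{propos_loc}
Let $B$ be a domain containing an infinite field, let $K=B_S$ be a localization of~$B$, and let $k\le n-2$. Assume that $\SL_n(K)=E_n(K)$ and $\NH_j(K)=0$ for $j<k$.
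\begin{enumerate}
\item If $\eta\in\NH_k(B)$ vanishes in $\NH_k(K)$, then $\eta(st)=0$ for some $s\in S$.
\item If\/ $\NH_k(B)=0$, then $\NH_k(K)=0$.
\end{enumerate}
\end{propos}

\begin{proof}
Consider the domain $D=B+tK[t]$. We have $D_S=K[t]$ and $sD=sB+tK[t]$ for $s\in S$. Hence
$$
\SL_n(D)=\CN_K\rtimes\SL_n(B),\qquad\Gamma_D(s)=\CN_K\rtimes\Gamma_B(s).
$$
By~\eqref{eq_split}, the $\SL_n(K)$-module $W^j(X_K)$, formed for the pair~$(B,S)$, is a direct summand of $\varinjlim H^j(\Gamma_D(s);\Q/\Z)$. By Corollary~\ref{cor_trivial} for the pair~$(D,S)$, the group $\SL_n(K)=E_n(K)$ acts trivially on it for $j\le k$. Proposition~\ref{propos_coinv} now gives an isomorphism
$$
H_k(\SL_n(B);X_K)\stackrel{\cong}{\longrightarrow}H_k(\SL_n(K);X_K)=\NH_k(K).
$$
The left-hand side is the kernel of $H_k(\SL_n(D))\to H_k(\SL_n(B))$. The ring~$D$ is the directed union of the polynomial rings $B[t/s]$, $s\in S$. So the left-hand side is the direct limit of copies of $\NH_k(B)$ along the maps $\eta\mapsto\eta(st)$. Both assertions follow.
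\end{proof}

We need the known case of degree one.

\begin{theorem}[Vorst~\cite{Vor81}; see also~\cite{Sta14}]\label{thm_Vorst}
If $R$ is essentially smooth over a field and $n\ge3$, then $\SL_n(R[t_1,\ldots,t_m])=E_n(R[t_1,\ldots,t_m])\,\SL_n(R)$. In particular, if $R$ is also local, then $\SL_n(R[t_1,\ldots,t_m])=E_n(R[t_1,\ldots,t_m])$.
\end{theorem}

The next proposition is deduced from Proposition~\ref{propos_loc} by Quillen's patching argument~\cite{Qui76}.

\begin{propos}\label{propos_lg}
Let $k\le n-2$. Assume that $\NH_j(R)=0$ for $j<k$ and all essentially smooth domains~$R$ over~$F$. Then, for every such domain~$B$, the map
$$
\NH_k(B)\longrightarrow\prod_{\fm}\NH_k(B_\fm)
$$
is injective, where $\fm$ runs over the maximal ideals of~$B$.
\end{propos}

\begin{proof}
Let $\xi$ lie in the kernel, and put
$$
J=\bigl\{s\in B\mid \xi(u+st)=\xi(u)\text{ in }H_k(\SL_n(B[u,t]))\bigr\}.
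$$
The substitutions $t\mapsto bt$ with $b\in B$ and $u\mapsto u+s't$ with $s'\in J$ show that $J$ is an ideal. The class $\eta=\xi(u+t)-\xi(u)$ lies in $\NH_k(B[u])$ and vanishes in $\NH_k(B_\fm[u])$. By Theorem~\ref{thm_Vorst} and our assumption, Proposition~\ref{propos_loc} applies to the ring~$B[u]$ and the set $S=B\setminus\fm$. So $J\not\subseteq\fm$. As $\fm$ is arbitrary, $1\in J$. Putting $u=0$, we get $\xi=\xi(0)=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm_MV}}\label{section_MV}

Put $G_A=E_n(A_S)$ and $G_B=E_n(B_S)$. The assumption on~$S$ gives $A_S=B_S+sA$ and $B_S\cap sA=sB$ for all $s\in S$. By the first equality, every elementary generator of~$G_A$ lies in the closure of~$G_B$, so $G_B$ is dense in~$G_A$. Using also the second equality and $\SL_n(B)\subseteq G_B$, we obtain
\begin{equation}\label{eq_dense}
G_A=\Gamma_A(s)\,G_B,\qquad\Gamma_A(s)\cap G_B=\Gamma_B(s).
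\end{equation}

For $R\in\{A,B\}$, let $Y_R$ be the homotopy fibre of the composite $EG_R\to BG_R\to\CK_n(R_S)$. The group~$G_R$ acts on~$Y_R$ by covering transformations. For $\Lambda\le G_R$, the quotient $Y_R/\Lambda$ is the homotopy fibre of $B\Lambda\to\CK_n(R_S)$. In particular, $Y_R/G_R$ is acyclic. The fibration $Y_R/G_R\to BG_R$ is pulled back from the simply connected space $\CK_n(R_S)$, so $G_R$ acts trivially on~$H_*(Y_R)$.

Let $X$ be the mapping cone of the map of complexes of free $G_A$-modules
$$
\Ind_{G_B}^{G_A}C_*(Y_B)\longrightarrow C_*(Y_A),
$$
where $C_*$ denotes singular chains. By acyclicity, $H_*(G_A;X)=0$. By~\eqref{eq_dense} and the Mackey formula,
\begin{equation}\label{eq_rel}
H_*(\Gamma_A(s);X)=H_*\bigl(Y_A/\Gamma_A(s),\,Y_B/\Gamma_B(s)\bigr).
\end{equation}
So there are exact sequences of $G_B$-modules
$$
W^{j-1}(C_*(Y_B))\longrightarrow W^j(X)\longrightarrow W^j(C_*(Y_A)),
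$$
whose first term is formed for~$(B,S)$ and whose other terms are formed for~$(A,S)$. For $j\le n-2$, the outer terms are trivial modules by Lemma~\ref{lem_complex}. Hence the perfect group~$G_B$ acts trivially on~$W^j(X)$. This module is smooth and $G_B$ is dense, so $G_A$ acts trivially too. By Proposition~\ref{propos_coinv}, the groups~\eqref{eq_rel} with $s=1$ vanish in degrees at most~$n-2$.

Let $\Phi_R$ be the homotopy fibre of $\CK_n(R)\to\CK_n(R_S)$. Since $\Gamma_R(1)=E_n(R)$, the natural map $Y_R/\Gamma_R(1)\to\Phi_R$ is a homotopy pullback of the acyclic map $BE_n(R)\to\CK_n(R)$. It is therefore a homology isomorphism, and $H_j(\Phi_A,\Phi_B)=0$ for $j\le n-2$.

Let $P$ be the homotopy pullback in the theorem. The map $\CK_n(B)\to P$ lies over $\CK_n(B_S)$ and induces $\Phi_B\to\Phi_A$ on homotopy fibres. By the Serre spectral sequence, $H_j(P,\CK_n(B))=0$ for $j\le n-2$. In particular, $P$ is connected and $H_1(P)=0$. The group $\pi_1P$ is a quotient of $\pi_2\CK_n(A_S)$, so it is abelian, and hence trivial. By the Whitehead theorem, $\CK_n(B)\to P$ is $(n-2)$-connected. An element of $\pi_k\CK_n(A)$ that vanishes in $\pi_k\CK_n(A_S)$ lifts to~$\pi_kP$, which gives the last assertion.

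\section{Frames in general position}\label{section_frames}

Fix $n$, and put $\Theta=\{\lambda^n\mid\lambda\in F^\times\}$. For an $F$-algebra~$\Omega$ and $j\ge1$, let
$$
G_j(\Omega)=\{g\in\GL_j(\Omega)\mid\det g\in\Theta\}.
$$
These groups contain enough scalar matrices for Lemma~\ref{lem_centre} below, while $G_n(\Omega)=F^\times\cdot\SL_n(\Omega)$ is still close to~$\SL_n(\Omega)$. The goal of this section is the following homological version of Horrocks' theorem.

\begin{propos}\label{propos_Horrocks}
Let $R=F[x_1,\ldots,x_m]$ with $m\ge1$, and let $k\le n-2$. Suppose that $\xi\in H_k(\SL_n(R))$ vanishes in $H_k(\SL_{n+1}(R))$. Then one can write $R=A[t]$, where $A$ is a polynomial $F$-algebra in $m-1$ variables, so that $\xi$ vanishes in $H_k(G_n(A_\fm[t]))$ for every maximal ideal $\fm\subseteq A$.
\end{propos}

The next two lemmas adapt arguments of Nesterenko and Suslin~\cite{NeSu89}. The alternating sum in the first proof is the one used by Schlichting~\cite{Sch17}.

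\begin{lem}\label{lem_centre}
Let a group~$G$ act linearly on an $F$-vector space~$V$. Assume that for each $\lambda\in F^\times$ some central element of~$G$ acts as multiplication by~$\lambda^n$. Then $H_*(G)\to H_*(V\rtimes G)$ is an isomorphism.
\end{lem}

\begin{proof}
It suffices to show that $H_i(G;H_j(V))=0$ for $j\ge1$. For $\lambda\in F$, let $\rho(\lambda)$ be the endomorphism of~$H_j(V)$ induced by multiplication by~$\lambda$. The $(j+1)$st cross effect of the functor~$H_j$ on abelian groups is the reduced $j$th homology of a smash product of $j+1$ connected spaces, so it vanishes. Hence $\rho$ is a polynomial map of degree at most~$j$ on the additive group of~$F$, that is, its $(j+1)$-fold finite differences vanish. By the Leibniz rule, $\lambda\mapsto\rho(\lambda^n)=\rho(\lambda)^n$ has degree at most~$nj$.

Since $F$ is infinite, there are $\lambda_1,\ldots,\lambda_{nj+1}\in F$ such that $\lambda_J=\sum_{i\in J}\lambda_i$ is nonzero for every nonempty set of indices~$J$. As $\rho(0)=0$, we obtain
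$$
\sum_{J\ne\varnothing}(-1)^{|J|+1}\rho(\lambda_J^n)=0.
$$
Each $\rho(\lambda_J^n)$ is the action of a central element, so it induces the identity of $H_i(G;H_j(V))$. The coefficients sum to~$1$, so this identity map is zero.
\end{proof}

Let $b_1,\ldots,b_{n+1}$ be the standard basis of~$\Omega^{n+1}$. We embed $G_j=G_j(\Omega)$ in $G=G_{n+1}$ as the lower right block; in particular, $G_n$ fixes~$b_1$. A \textit{frame} is a sequence of vectors of~$\Omega^{n+1}$ that extends to a basis. For $0\le p\le n-1$, let $C_p(\Omega)$ be the free abelian group on the frames $(v_0,\ldots,v_p)$. With the usual simplicial differential, these groups form a complex of $G$-modules~$C_*(\Omega)$.

\begin{lem}\label{lem_inj}
The map $H_k(G_n)\to H_k(G;C_*(\Omega))$ given by the $G_n$-invariant $0$-cycle~$(b_1)$ is injective for all~$k$.
\end{lem}

\begin{proof}
Consider the $1$-cycles
$$
\tau_i=(b_{2i-1},b_{2i})-(b_{2i-1},b_{2i}-b_{2i-1})+(b_{2i},b_{2i}-b_{2i-1}).
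$$
Writing $*$ for concatenation, define chains $\zeta_p\in C_p(\Omega)$ by
$$
\zeta_0=(b_1),\qquad\zeta_{2i-1}=\tau_1*\cdots*\tau_i,\qquad\zeta_{2i}=\zeta_{2i-1}*(b_{2i+1}).
$$
Then $\partial\zeta_{2i-1}=0$ and $\partial\zeta_{2i}=\zeta_{2i-1}$ for $i\ge1$, and $\zeta_p$ is fixed by~$G_{n-p}$. Put $C'_p=\Z[G/G_{n-p}]$ for $0\le p\le n-1$. Define the differential $C'_p\to C'_{p-1}$ to be the natural projection for even~$p$ and zero for odd~$p$. Then $gG_{n-p}\mapsto g\zeta_p$ is a chain map $\psi\colon C'_*\to C_*(\Omega)$.

We claim that each~$\psi_p$ induces an isomorphism on $H_*(G;-)$. The group~$G$ is transitive on frames of length $p+1\le n$, and the stabilizer of $\beta=(b_1,\ldots,b_{p+1})$ is $\Hom(\Omega^{n-p},\Omega^{p+1})\rtimes G_{n-p}$. The scalar matrix $\lambda^{-n}\in G_{n-p}$ acts on the first factor as~$\lambda^n$. By Lemma~\ref{lem_centre} and Shapiro's lemma, $gG_{n-p}\mapsto g\beta$ induces an isomorphism on $H_*(G;-)$. The chain~$\zeta_p$ is a combination, with coefficients summing to~$1$, of frames $h\beta$ with $h$ in the upper left block $\SL_{p+1}(\Omega)$. Such an~$h$ centralizes~$G_{n-p}$, so $gG_{n-p}\mapsto gh\beta$ induces the same isomorphism. This proves the claim.

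Thus $H_k(G;C'_*)\cong H_k(G;C_*(\Omega))$. Since $C'_0$ is a direct summand of the complex~$C'_*$, the group $H_k(G;C'_0)=H_k(G_n)$ is a direct summand of $H_k(G;C'_*)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_Horrocks}]
Put $\Pi=\SL_{n+1}(R)$. We introduce a complex of formal frames. Its vertices of label~$0$ are the vectors in the orbit~$\Pi b_1$. For each $i\ge1$, its vertices of label~$i$ are the symbols $(g,i)$ with $g\in\Pi$. The group~$\Pi$ acts on the vertices by left multiplication. Let $\CC_p$ be the free abelian group on the sequences of $p+1$ vertices with pairwise distinct labels. Any cycle can be coned off using a new label, so $\CC_*$ is a resolution of~$\Z$. Hence $H_k(\Pi;\CC_{\le k+1})=H_k(\Pi)$.

The $0$-cycle~$(b_1)$ is fixed by~$\SL_n(R)$ and gives a map $H_k(\SL_n(R))\to H_k(\Pi;\CC_{\le k+1})$, which kills~$\xi$ by assumption. Homology commutes with direct limits. So $\xi$ already vanishes in $H_k(\Pi;\CC')$ for a subcomplex $\CC'\subseteq\CC_{\le k+1}$ that contains~$(b_1)$ and is spanned by finitely many orbits of sequences. Choose representatives of these orbits. Each has length at most $k+2\le n$. Extend it to length exactly~$n$ by adding vertices $(1,i)$ with new labels.

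For each positive label~$i$ that now occurs, let $w_i$ be a column of $n+1$ indeterminates, and let $w$ denote the collection of all these indeterminates. Replace each vertex $(g,i)$ by the column~$gw_i$ and keep the vertices of label~$0$. The extended representatives become finitely many $(n+1)\times n$ matrices $M_\alpha(w)$ over~$R[w]$. They have the following property.
\begin{itemize}
\item[$(*)$] For any homomorphism from~$R$ to an algebraically closed field, the locus of those~$w$ for which the image of $M_\alpha(w)$ has rank less than~$n$ has codimension~$2$.
\end{itemize}
Indeed, the matrices~$g$ are invertible and the labels are distinct. So, as $w$ varies, $M_\alpha(w)$ runs over all $(n+1)\times n$ matrices, or over all such matrices with one prescribed nonzero column. In the first case the degenerate matrices have codimension~$2$. The second case reduces to the same fact for $n\times(n-1)$ matrices by passing to the quotient by that column.

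In particular, each $M_\alpha(w)$ has a nonzero maximal minor $\delta_\alpha\in F[w][x_1,\ldots,x_m]$. Choose $d$ greater than all exponents of the~$x_i$ in these minors, and put
$$
t=x_m,\qquad y_i=x_i-t^{d^i}\quad(1\le i<m),\qquad A=F[y_1,\ldots,y_{m-1}].
$$
Then $R=A[t]$. Distinct monomials in the~$x_i$ with exponents less than~$d$ become monic polynomials in~$t$ of distinct degrees. So the leading coefficient of~$\delta_\alpha$ with respect to~$t$ is a nonzero polynomial $c_\alpha\in F[w]$.

Fix a maximal ideal $\fm\subseteq A$. Put $\Omega=A_\fm[t]$, and let $\kappa$ be an algebraic closure of~$A/\fm$. By~$(*)$, the pairs $(w,t)$ over~$\kappa$ at which $M_\alpha(w)$ has rank less than~$n$ form a subvariety of codimension at least~$2$. Its projection to the space of~$w$ is therefore not dense. Since $F$ is infinite, we can give~$w$ a value with coordinates in~$F$ that avoids all these projections and satisfies $c_\alpha(w)\ne0$ for all~$\alpha$.

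For this value of~$w$, let $J_\alpha\subseteq\Omega$ be the ideal of maximal minors of~$M_\alpha(w)$. It contains a monic polynomial, so $\Omega/J_\alpha$ is a finitely generated $A_\fm$-module. Its reduction modulo~$\fm$ is zero, because the minors have no common root in~$\kappa$. By Nakayama's lemma, $J_\alpha=\Omega$. The cofactor expansion now shows that $M_\alpha(w)$ can be completed by one column to a matrix of determinant~$1$. Thus the columns of~$M_\alpha(w)$ form a frame.

Consequently, the rule $(g,i)\mapsto gw_i$ defines a $\Pi$-equivariant chain map $\CC'\to C_*(\Omega)$ that sends $(b_1)$ to~$(b_1)$. So $\xi$ vanishes in $H_k(G_{n+1}(\Omega);C_*(\Omega))$. By Lemma~\ref{lem_inj}, it vanishes in $H_k(G_n(\Omega))$.
\end{proof}

\section{Proofs of Theorems~\ref{thm_poly} and~\ref{thm_smooth}}\label{section_proofs}

We use the following local form of Gabber's presentation lemma. It is obtained from \cite[Theorem~3.1.1]{CHK97} by taking the closed subvariety to be the reduced divisor of~$f$ and localizing.

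\begin{theorem}[Gabber]\label{thm_Gabber}
Let $A$ be a local ring of a smooth variety over an infinite field~$F$, and let $f\ne0$ lie in its maximal ideal. Then there are a subring $B\subseteq A$, which is the localization of a polynomial $F$-algebra at a prime ideal, and an element $h\in B$ such that $A_h=A_f$ and $B/hB\to A/hA$ is bijective.
\end{theorem}

Since $h$ is not a zero divisor in~$A$ or~$B$, the maps $B/h^cB\to A/h^cA$ are then bijective for all~$c$.

\begin{propos}\label{propos_main}
If $R$ is an essentially smooth domain over an infinite field and $k\le n-2$, then $\NH_k(R)=0$.
\end{propos}

\begin{proof}
We argue by induction on~$k$, simultaneously for all $n\ge k+2$ and all infinite fields. The case $k=0$ is trivial. The case $k=1$ follows from Theorem~\ref{thm_Vorst}, since $E_n(R[t])$ is perfect. Let $k\ge2$. By the induction hypothesis, Proposition~\ref{propos_lg} is available in degree~$k$ for all $n\ge k+2$. We treat four classes of rings in turn.

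\textsl{Polynomial rings.} Let $R=F[x_1,\ldots,x_m]$. We first claim that, for $n\ge k+2$, any class $\xi\in H_k(\SL_n(R))$ that vanishes in $H_k(\SL_{n+1}(R))$ comes from $H_k(\SL_n(F))$. We use induction on~$m$, the case $m=0$ being trivial. Write $R=A[t]$ as in Proposition~\ref{propos_Horrocks}, and let $K=A_\fm$ for a maximal ideal~$\fm$. Then $\xi$ vanishes in $H_k(G_n(K[t]))$, and hence so does $\xi-\xi(0)$.

We have $G_n(K[t])=\CN_K\rtimes G_n(K)$ and $G_n(K)/\SL_n(K)=\Theta$. Since $\NH_j(K)=0$ for $j<k$, the Lyndon--Hochschild--Serre spectral sequence gives
$$
H_k(G_n(K);X_K)=\NH_k(K)_\Theta=\NH_k(K).
$$
The last equality holds because every element of~$\Theta$ is the determinant of a scalar $n\times n$ matrix. By~\eqref{eq_split}, $\NH_k(K)$ injects into $H_k(G_n(K[t]))$. So $\xi-\xi(0)$ vanishes in $\NH_k(A_\fm)$ for all~$\fm$, and $\xi=\xi(0)$ by Proposition~\ref{propos_lg}. The class $\xi(0)\in H_k(\SL_n(A))$ vanishes in $H_k(\SL_{n+1}(A))$, so the claim follows by induction.

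Let $\overline H_k(n)$ be the kernel of the map $H_k(\SL_n(R))\to H_k(\SL_n(F))$ given by evaluation at the origin. By the claim, $\overline H_k(n)\to\overline H_k(n+1)$ is injective for all $n\ge k+2$. By Quillen's theorem~\cite{Qui73}, $K_*(F)\cong K_*(R)$. Hence $\SL(R)=E(R)$ and $B\SL(F)^+\to B\SL(R)^+$ is a homotopy equivalence, so the direct limit of the groups $\overline H_k(n)$ is zero. Therefore $\overline H_k(n)=0$ for all $n\ge k+2$. As this holds for every~$m$, we get $\NH_k(R)=0$.

\textsl{Localizations of polynomial rings at prime ideals.} For these rings $\SL_n=E_n$, and $\NH_k=0$ by Proposition~\ref{propos_loc}(2) and the previous case.

\textsl{Local rings.} Let $R$ be local and essentially smooth over an infinite field. By Theorem~\ref{thm_Vorst}, $\SL_n(R[t])=E_n(R[t])$. The spaces $\CK_n(R)$ and $\CK_n(R[t])$ are simply connected, and $\NH_j(R)=0$ for $j<k$. So the relative Hurewicz theorem gives
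\begin{equation}\label{eq_Hur}
\NH_k(R)\cong\ker\bigl(\pi_k\CK_n(R[t])\to\pi_k\CK_n(R)\bigr),
\end{equation}
where the map is evaluation at $t=0$.

Let $A$ be such a local ring and $L$ its fraction field. The first case, over the field~$L$ and with $m=0$, gives $\NH_k(L)=0$. So we may assume that $A\ne L$. Let $\alpha$ lie in the right-hand side of~\eqref{eq_Hur} for $R=A$. By~\eqref{eq_Hur} for $R=L$, it vanishes in $\pi_k\CK_n(L[t])$. The functor $\pi_k\CK_n$ commutes with filtered colimits, since homology does and the spaces are simply connected. Hence $\alpha$ vanishes in $\pi_k\CK_n(A_f[t])$ for some nonzero~$f$ in the maximal ideal of~$A$. Choose $B$ and~$h$ by Theorem~\ref{thm_Gabber}. Theorem~\ref{thm_MV} applies to $B[t]\subseteq A[t]$ and $S=\{h^c\mid c\ge0\}$, and shows that $\alpha$ comes from $\pi_k\CK_n(B[t])$. By the previous case and~\eqref{eq_Hur}, this group equals $\pi_k\CK_n(B)$. So $\alpha$ comes from $\pi_k\CK_n(A)$. Its value at $t=0$ is zero, and therefore $\alpha=0$.

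\textsl{The general case} follows from the local case by Proposition~\ref{propos_lg}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_poly} and~\ref{thm_smooth}]
Theorem~\ref{thm_poly} is the case $R=F$ of Theorem~\ref{thm_smooth}. An essentially smooth algebra is a finite product of domains, so by the K\"unneth formula we may assume that $R$ is a domain. For $G=\SL_n$, apply Proposition~\ref{propos_main} to the rings $R[t_1,\ldots,t_i]$ with $0\le i<m$.

For $G=\GL_n$, note that $R[t_1,\ldots,t_m]^\times=R^\times$, and compare the Lyndon--Hochschild--Serre spectral sequences of the two determinant extensions. The map between their $E^2$ pages is bijective in the rows $q\le n-2$. So the map on~$H_k$ is surjective for $k\le n-2$. It is injective because evaluation at the origin is a left inverse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_K}]
By Theorem~\ref{thm_Vorst}, $\SL_n=E_n$ for both rings. By Theorem~\ref{thm_smooth} and the Whitehead theorem, the map $\CK_n(R)\to\CK_n(R[t_1,\ldots,t_m])$ is $(n-2)$-connected. It has a left inverse, so it is bijective on~$\pi_k$ for all $k\le n-2$.
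\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_weak}]
There is a spectral sequence converging to $H_*(B\Sing G(R))$ in which $E^1_{p,q}$ is the $q$th homology of the group of $p$-simplices of $\Sing G(R)$. By Theorem~\ref{thm_smooth}, each row with $q\le n-2$ comes from a constant simplicial abelian group. In these rows $E^2_{0,q}=H_q(G(R))$ and $E^2_{p,q}=0$ for $p>0$. Both assertions follow.
\end{proof}

\end{document}
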